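\documentclass{amsproc}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{set}[thm]{Setup}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\G{{\mathbb G}}
\def\cO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cT{{\mathcal T}}
\def\fa{{\mathfrak a}}
\def\fg{{\mathfrak g}}
\def\fv{{\mathfrak v}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Fano manifolds with two subvarieties at maximal distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two disjoint subvarieties of a complex Fano manifold are
joined by a chain of rational curves whose anticanonical degree is at
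most the sum of their codimensions. In Picard number one, equality
forces the existence of a $\C^*$-action. We deduce a numerical
characterization of all irreducible Hermitian symmetric spaces, and we
describe the Fano manifolds of Picard number one containing two
disjoint subvarieties whose codimensions add up to the pseudoindex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a complex Fano manifold of dimension $n$. One often tries
to recognize $X$ from its subvarieties and from the rational curves
that meet them. Sato did this for varieties swept out by large linear
spaces (cf. \cite{S}). Mu\~noz and Sol\'a Conde recovered the
grassmannian $\G(1,r+1)$ from a covering family of grassmannians
$\G(1,r)$ (cf. \cite{MS}, see also \cite{MOS}). In such results the
subvarieties are prescribed up to isomorphism. By contrast, the theorem
of Cho, Miyaoka and Shepherd-Barron is purely numerical: if all rational
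curves in $X$ have anticanonical degree at least $n+1$, then
$X\cong\P^n$ (cf. \cite{CMS}). We look for a statement of the second
kind that applies to arbitrary subvarieties and detects grassmannians
and the other Hermitian symmetric spaces.

Two lines of work are close to ours. The first concerns chains of
rational curves joining two general points. The classical bounds for
their degree are quadratic in $n$ when the Picard number is one and
exponential in general (cf. \cite{C}, \cite{KMM}, \cite{K}), and their
lengths are studied in \cite{HK} and \cite{W}. The second concerns
$\C^*$-actions. Euler-symmetric varieties are introduced in \cite{FH},
actions of small bandwidth are described in \cite{ORSW}, and Hermitian
symmetric spaces are recognized from suitable actions in \cite{L} and
\cite{OS}. In those papers the action is part of the hypotheses. Here
we construct it from the degrees of chains.

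Define the {\it distance} $\delta(Z,Z')$ between two subvarieties of
$X$ as the least anticanonical degree of a chain of rational curves
meeting both. Our main result is an algebraic counterpart of the
diameter bound of Myers and the rigidity theorem of Cheng (compare
\cite{Z} for K\"ahler metrics).

\begin{thm}\label{thm:main}
Let $X$ be a Fano manifold and let $Z_0,Z_\infty\subset X$ be disjoint
subvarieties of codimensions $e_0,e_\infty$. Then
$$\delta(Z_0,Z_\infty)\leq e_0+e_\infty,$$
with equality if $Z_0$ and $Z_\infty$ are the source and the sink of
an equalized $\C^*$-action. Conversely, assume that equality holds and
that $\rho(X)=1$. Then:
\begin{itemize}
\item[\rm\ref{thm:main}.1.] $X$ admits a $\C^*$-action whose source
and sink have codimensions $e_0$ and $e_\infty$, and normal weights
$1$ and $-1$, respectively;
\item[\rm\ref{thm:main}.2.] if $X$ is not of linear type, $Z_0$ and
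$Z_\infty$ are themselves the source and the sink of an equalized
$\C^*$-action. In particular they are smooth.
\end{itemize}
\end{thm}

Linear type means that all the varieties of minimal rational tangents
are unions of linear spaces of positive dimension. Some restriction is
needed in \ref{thm:main}.2, as a point and a hypersurface in $\P^n$
show. We do not prove \ref{thm:main}.2 for manifolds of linear type
other than $\P^n$. This does not affect the two applications below, in
which nothing is assumed on minimal rational tangents.

\begin{thm}\label{thm:hss}
Let $X$ be a Fano manifold of dimension $n$ with $\rho(X)=1$. Let
$X^\circ$ be the set of points $x$ such that
$\delta(x,Z)\geq n+\codim Z$ for some subvariety $Z\subset X$.
\begin{itemize}
\item[\rm\ref{thm:hss}.1.] If $X^\circ\neq\emptyset$, then $X^\circ$
is an open orbit of $\Aut(X)$, each of its points is the source of an
equalized action, and $X$ is an equivariant compactification of the
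vector group $\C^n$.
\item[\rm\ref{thm:hss}.2.] $X$ is an irreducible Hermitian symmetric
space if and only if $X^\circ=X$. This holds if and only if
$X^\circ\neq\emptyset$ and $\Aut(X)$ is reductive.
\end{itemize}
\end{thm}

When $Z$ is a divisor not containing $x$, the condition says that all
rational curves through $x$ have degree at least $n+1$, as in
\cite{CMS}. For $\G(k,r)$ with $2k<r$ one takes $Z=\G(k,r-k-1)$.

\begin{thm}\label{thm:drum}
Let $X$ be a Fano manifold of dimension $n$ and pseudoindex $\iota$,
with $\rho(X)=1$. Let $Z_0,Z_\infty$ be disjoint subvarieties whose
codimensions satisfy $e_0+e_\infty\leq\iota$. Then
$e_0+e_\infty=\iota$ and either:
\begin{itemize}
\item[\rm\ref{thm:drum}.1.] $X\cong\P^n$, or
\item[\rm\ref{thm:drum}.2.] $Z_0\cup Z_\infty$ is the whole fixed
locus of an equalized $\C^*$-action.
\end{itemize}
If moreover $n=2r\geq 4$ and $(e_0,e_\infty)=(2,r)$, then
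$X\cong\G(1,r+1)$, $Z_0\cong\G(1,r)$ and $Z_\infty\cong\P^r$.
\end{thm}

Thus the pair $\G(1,r)\subset\G(1,r+1)$ of \cite{MS} can be recognized
with no projective embedding, and with no information on the
subvarieties beyond their dimensions and their being disjoint.

Section \ref{sec:prelim} collects what we need on torus actions and
minimal rational curves. In Section \ref{sec:chains} we prove the
inequality. We degenerate very free curves, discard the components that
are not needed to join $Z_0$ and $Z_\infty$, and show that what remains
moves in a family of at least the expected dimension. This idea was
suggested by the analytic construction in \cite{DGX}, where bubbles are
discarded in order to lower the area of a disc. In case of equality our
family is a finite cover of $X$ with a $\C^*$-action. A theorem of
Hwang and Mok makes this action descend unless $X$ is of linear type,
and that case is treated in Section \ref{sec:linear}. The three
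theorems are proved in Section \ref{sec:proof}.

\subsection{Conventions and definitions.}

All varieties are defined over $\C$, subvarieties are closed and
irreducible, and $X$ is a Fano manifold of dimension $n\geq 2$. The
{\it degree} of a curve in $X$, or of a map from a curve to $X$, is
taken with respect to $-K_X$. The {\it pseudoindex} is the least degree
of a rational curve. A {\it chain} is a connected union of rational
curves, and subvarieties that meet are at distance zero. Since the
spaces of stable maps are proper, the set $\{x:\delta(x,Z)\leq d\}$ is
closed for every $Z$ and $d$. We write $\G(k,r)$ for the grassmannian
of $k$-planes in $\P^r$.

Given a nontrivial $\C^*$-action on a normal projective variety, set
$x_0=\lim_{t\to0}tx$ and $x_\infty=\lim_{t\to\infty}tx$. The {\it
orbit map} of $x$ is the extension of $t\mapsto tx$ to $\P^1$. The
{\it source} and the {\it sink} are the fixed components swept out by
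$x_0$ and $x_\infty$ for general $x$. An action on $X$ is {\it
equalized} if it is free outside the fixed locus or, equivalently, if
all tangent weights at fixed points are $0$ or $\pm1$.

\section{Preliminaries}\label{sec:prelim}

We will use the decomposition of Bia{\l}ynicki-Birula (cf. \cite{BB})
without further mention. It allows us to compute the distance from the
source to the sink.

\begin{lemma}\label{lem:action}
Let $\C^*$ act nontrivially on $X$, with source $X_0$ and sink
$X_\infty$, and let $b$ be the degree of the general orbit map. Then:
\begin{itemize}
\item[\rm\ref{lem:action}.1.] $b\geq\codim X_0+\codim X_\infty$, with
equality if and only if the normal weights along $X_0$ and $X_\infty$
are $1$ and $-1$, respectively;
\item[\rm\ref{lem:action}.2.] $b\geq\delta(X_0,X_\infty)$, with
equality if and only if the action is equalized.
\end{itemize}
\end{lemma}

\begin{proof}
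Let $\mu(p)$ be the sum of the tangent weights at a fixed point $p$.
The orbit map of $x$ has degree $\mu(x_0)-\mu(x_\infty)$. The normal
weights are positive along $X_0$ and negative along $X_\infty$, which
gives \ref{lem:action}.1.

If $x$ has a finite stabilizer of order $w$, its orbit closure has
degree $(\mu(x_0)-\mu(x_\infty))/w$. A fixed point outside the sink has
a positive weight, and one outside the source has a negative weight.
Hence the orbit of $x$ is part of a sequence of orbits leading from
$X_0$ to $X_\infty$, each starting where the previous one ends. This
chain has degree at most $b$, and less than $b$ if $w>1$.

Suppose that the action is equalized and let $C$ be a chain joining
$X_0$ and $X_\infty$. The cycle $\lim_{t\to0}tC$ has the same degree,
is connected, and meets $X_0$ and $X_\infty$. Its components are either
pointwise fixed or orbit closures. The intervals
$[\mu(x_\infty),\mu(x_0)]$ of the latter cover
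$[\mu(X_\infty),\mu(X_0)]$, so $C$ has degree at least $b$.
\end{proof}

A {\it minimal component} is a dominating component of the space of
rational curves on $X$ whose members through a general point $x$ form a
proper family. Their tangent directions at $x$ form the variety of
minimal rational tangents $\mathcal{C}_x$ (cf. \cite{HM}). We say that
$X$ is {\it of linear type} if, for every minimal component,
$\mathcal{C}_x$ is a union of linear spaces of positive dimension.

\begin{thm}[\cite{HM}, {\cite[Thm.~1.3]{H2}}]\label{thm:rigid}
Assume that $\rho(X)=1$ and that $\mathcal{C}_x$ is nonlinear or finite
for some minimal component. Then
$H^0(Y,\pi^*T_X)=\pi^*H^0(X,T_X)$ for every finite surjective morphism
$\pi:Y\to X$ from a normal variety.
\end{thm}

\begin{thm}[{\cite[Thm.~3.1]{A}, \cite[Props.~2.1, 2.2]{H1}}]
\label{thm:linear}
Assume that $\mathcal{C}_x$ is a union of linear spaces of dimension
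$k-1$. Then there exist a finite surjective morphism $p:U\to X$ from a
normal variety, a dense open set $U^0\subset U$ on which $p$ is
\'etale, and a $\P^k$-bundle $U^0\to M$ with the following property.
For general $x$, the tangent spaces to the fibers at the points of
$p^{-1}(x)$ give the components of $\mathcal{C}_x$, and these are
pairwise disjoint.
\end{thm}

\section{Chains joining two subvarieties}\label{sec:chains}

In this section the Picard number of $X$ is arbitrary.

\begin{set}\label{setup}
Let $Z_0,Z_\infty\subset X$ be disjoint subvarieties of codimensions
$e_0,e_\infty$, and put $e=e_0+e_\infty$. Fix an embedding
$X\subset\P^N$ given by $|-aK_X|$.
\end{set}

\begin{notn}
Let $\cG_D$ be the projective moduli space of stable maps of genus zero
to $X\times\P^1$ having degree $D$ over $X$ and degree one over $\P^1$
(cf. \cite{FP}). A point $\phi\in\cG_D$ consists of the graph of a map
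$f:\P^1\to X$, its {\it main map}, and of finitely many trees
$T_t\to X$ attached over points $t\in\P^1$. Those with $t\neq0,\infty$
are the {\it side trees}. Removing them we obtain the {\it core} of
$\phi$.

Let $Q_D$ be the projective space of $(N+1)$-tuples of binary forms of
degree $aD$. There is a morphism $c:\cG_D\to Q_D$ which sends $\phi$ to
the tuple defining $f$, multiplied by a form vanishing to order
$a\deg T_t$ at each $t$ (cf. \cite{G}, \cite[Lemma~2.6]{LLY}).

Let $\cH_D\subset\cG_D$ be the set of very free maps $f:\P^1\to X$ with
$f(0)\in Z_0$ and $f(\infty)\in Z_\infty$. Evaluation at two points is
smooth on very free maps, so $\cH_D$ has pure dimension $n+D-e$. It is
nonempty for some $D$, since any two points of $X$ lie on a very free
curve (cf. \cite{KMM}, \cite[IV.3.9]{K}). We say that $\phi$ is {\it
admissible} if it lies in the closure of some $\cH_D$. The core of an
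admissible map joins $Z_0$ and $Z_\infty$.
\end{notn}

Consider a side tree $g:T\to X$, with attaching point $q$. We say that
it is {\it unobstructed} if the obstruction space for deforming it as a
pointed stable map, with $g(q)$ fixed, is zero. These deformations then
have dimension $\deg T-2$. The next lemma is a variant of the comb
construction of \cite{GHS}.

\begin{lemma}\label{lem:teeth}
For every admissible map there is an admissible map with the same core
whose side trees are unobstructed.
\end{lemma}

\begin{proof}
By Serre duality, the dual of the obstruction space of $T$ is the
kernel $O(T)$ of the map induced by $dg$,
$$H^0(T,g^*\Omega_X\otimes\omega_T(q))\longrightarrow
H^0(T,\Omega_T\otimes\omega_T(q)).$$
Let $0\neq\eta\in O(T)$, and let $r\neq q$ be a smooth point of $T$
with $\eta(r)\neq0$. The derivatives of very free curves through $g(r)$
fill an open subset of the tangent space. So we may attach at $r$ a
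very free curve $R$ whose derivative is not annihilated by $\eta(r)$.
Put $T'=T\cup R$.

An element $\eta'\in O(T')$ vanishes on $R$, where the bundle is
negative. Hence it has no pole at $r$ along $T$, and it restricts to an
element of $O(T)$. Write the node as $uv=0$, with $u$ a coordinate on
$T$. Then $\eta'=u\alpha\otimes du/u$ for a local section $\alpha$ of
$g^*\Omega_X$. If $dg(\alpha)=A\,du+B\,dv$, we get
$$0=u\,dg(\alpha)=uA(u,0)\,du+B(0,0)\,u\,dv.$$
As $u\,dv$ is a nonzero torsion element of $\Omega_{T'}$, this forces
$B(0,0)=0$. That is, $\eta'|_T(r)$ annihilates the derivative of $R$.
Therefore $\dim O(T')<\dim O(T)$.

It remains to see that attaching $R$ preserves admissibility, for then
we may repeat the process. Write the given map as a limit of maps
$f_s\in\cH_D$, and extend $r$ to a local section $r(s)$ of this family.
Being free, $R$ deforms to very free curves $R_s$ through $f_s(r(s))$.
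On the union of $f_s$ and $R_s$, the pull-back of $T_X$ twisted down by
the points $0$ and $\infty$ has no $H^1$. So this union is a limit of
very free maps with the same values at $0$ and $\infty$. It is thus
admissible, and so is its limit.
\end{proof}

\begin{lemma}\label{lem:dim}
Let $d$ be the least degree of the core of an admissible map. There is
a closed subset $Y\subset Q_d$ of dimension at least $n+d-e$, all of
whose points are images of cores of admissible maps.
\end{lemma}

\begin{proof}
Take an admissible $\phi$ with core of degree $d$ and unobstructed side
trees $T_1,\dots,T_k$. Say that $T_i$ has degree $d_i$ and lies over
$t_i$, and put $D=d+\sum d_i$. Choose general homogeneous coordinates
$x_0,\dots,x_N$. Each of them has $ad_i$ simple zeros on $T_i$, and all
these zeros are distinct smooth points, different from the attaching
point. We mark them. This gives $m_i=(N+1)ad_i$ points on $T_i$, and
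$m=\sum m_i$ points in total, each of which is assigned to a
coordinate. Denote by $\tilde\phi$ the resulting $m$-pointed stable
map.

Consider the $m$-pointed maps $(f,p_1,\dots,p_m)$ such that $f\in\cH_D$
and each $p_l$ is a simple zero of its assigned coordinate. They form a
variety \'etale over $\cH_D$, whose closure in the space of pointed
stable maps contains $\tilde\phi$. Let $M$ be a component of this
closure through $\tilde\phi$. Then $\dim M=n+D-e$ and $c:M\to Q_D$ is
generically finite.

Projection to $\P^1$ gives a morphism $\kappa$ from $M$ to the smooth
$m$-dimensional variety $P=\overline{M}_{0,m}(\P^1,1)$. Let
$S\subset P$ be the locus where, for all $i$, the $i$-th group of
points lies over $t_i$. It is isomorphic to
$\prod\overline{M}_{0,m_i+1}$, so it has codimension $2k$.

For every $\psi\in M$, the $j$-th form of $c(\psi)$ is divisible by the
product of the linear forms vanishing at the images in $\P^1$ of the
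points assigned to $x_j$, because this is a closed condition. Hence, if
$\kappa(\psi)\in S$, then $c(\psi)$ is divisible by
$h=\prod(z-t_i)^{ad_i}$. So $\psi$ has a tree of degree at least $d_i$
over $t_i$. By the minimality of $d$, the degree is exactly $d_i$ and
$c(\psi)/h$ is the image of the core of $\psi$. We set
$$Y=\{c(\psi)/h:\ \psi\in\kappa^{-1}(S)\}.$$

In order to bound $\dim Y$ we must disregard the moduli of the trees
over $0$ and $\infty$, on which we have no control. So we take the
Stein factorization
$$M\stackrel{s}{\longrightarrow}M'\longrightarrow Q_D\times P$$
of $(c,\kappa)$, and put $o=s(\tilde\phi)$. The variety $M'$ is
irreducible of dimension $\dim M$. Since $P$ is smooth, the preimage
$\Sigma\subset M'$ of $S$ satisfies $\dim_o\Sigma\geq\dim M-2k$. Let
$\Phi\subset\Sigma$ be the fiber over $c(\phi)$. We claim that
\begin{equation}\label{eq:fiber}
\dim_o\Phi\leq\sum(d_i-2).
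\end{equation}
This implies $\dim Y\geq\dim M-\sum d_i=n+d-e$, as required.

Let $\cT_i$ be the space of $(m_i+1)$-pointed stable maps to $X$ of
degree $d_i$ sending the first $m_i$ points to their assigned
hyperplanes, and the last one to the image of the attaching point of
$T_i$. Put $\cT=\prod\cT_i$. All points of $s^{-1}(\Phi)$ have the same
main map as $\phi$. Taking their marked side trees we get a continuous
map $\tau:s^{-1}(\Phi)\to\cT$. We have $\kappa=\kappa'\circ\tau$ there,
where $\kappa':\cT\to S$ stabilizes the source curves.

Since the $T_i$ are unobstructed and transversal to the hyperplanes,
$\tau(\tilde\phi)$ has an open neighborhood $\cT^0$ of dimension
$\sum(d_i-2)$. Shrinking it, we may assume that for its members the
pointed source curves are stable and the marked points form the whole
divisors of the coordinates. On a tree, the function $x_j/x_0$ is
determined by its divisor and its value at the attaching point. Hence
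$\kappa'$ is injective on $\cT^0$.

The fiber $s^{-1}(o)$ is connected and $\kappa$ is constant on it, so
$\tau$ is constant on it as well. As $s$ is proper, a neighborhood of
$o$ in $\Phi$ is therefore mapped into $\kappa'(\cT^0)$. The map
$\Phi\to S$ is finite, and (\ref{eq:fiber}) follows.
\end{proof}

\begin{prop}\label{prop:bound}
In the situation of \ref{setup} we have $\delta(Z_0,Z_\infty)\leq e$.
If equality holds, there exist a normal variety $Y$ with a
$\C^*$-action and a finite surjective morphism $\pi:Y\to X$ such that,
for general $y\in Y$, the map $f_y(t)=\pi(ty)$ has degree $e$ and
satisfies $f_y(0)\in Z_0$ and $f_y(\infty)\in Z_\infty$.
\end{prop}

\begin{proof}
The tuples given by Lemma \ref{lem:dim} have no common zero at $z=1$.
Evaluation at $1$ is thus a linear projection whose center misses that
closed set. It is therefore a finite morphism, with values in $X$.
Hence $n+d-e\leq n$, and $\delta(Z_0,Z_\infty)\leq d\leq e$.

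Assume that equality holds. Let $\mathcal{Y}\subset Q_e$ be the image
of the set of all $\psi\in\cG_e$ that meet $Z_0\times\{0\}$ and
$Z_\infty\times\{\infty\}$. It is closed, and it is invariant under the
action $(ty)(z)=y(tz)$. No such $\psi$ has side trees, since its core
would have degree less than $e$. So evaluation at $1$ is again a finite
morphism $\mathcal{Y}\to X$. By Lemma \ref{lem:dim}, $\mathcal{Y}$ has
a component of dimension $n$. Let now $Y$ denote its normalization, and
let $\pi(y)=y(1)$, so that $\pi(ty)=y(t)$.

Suppose that every $y\in Y$ has a common zero at $0$, that is, comes
from a map with a tree over $0$. Removing that tree leaves a chain of
degree less than $e$ joining $\pi(y)$ to $Z_\infty$. Taking
$\pi(y)\in Z_0$ we get a contradiction. The same holds at $\infty$.
Thus the general $y$ comes from a map with no trees, which is $f_y$.
\end{proof}

\section{Manifolds of linear type}\label{sec:linear}

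Theorem \ref{thm:rigid} is not available for manifolds of linear type.
Following the method of \cite{H1} and \cite{H2}, we compare the
branches of a multivalued vector field along the minimal rational
curves. We will see that the action descends after a conjugation.

\begin{set}\label{setup2}
Assume that $\rho(X)=1$, that $X\not\cong\P^n$ and that $X$ is of
linear type. Fix a minimal component, and let $p:U\to X$ and $U^0\to M$
be as in Theorem \ref{thm:linear}. Let $\overline{K}$ be an algebraic
closure of $K=\C(X)$, and put $\Gal=\Gal(\overline{K}/K)$.

A {\it sheet} is a $K$-embedding $j:\C(U)\to\overline{K}$. The group
$\Gal$ permutes the sheets transitively. Let $\Lambda_j$ be the
algebraic closure of $j(\C(M))$ in $\overline{K}$, and let $F_j$ be the
space of derivations of $\overline{K}$ vanishing on $\Lambda_j$. By
Theorem \ref{thm:linear}, $F_i\cap F_j=0$ for $i\neq j$.

Let $\fv$ be the $\C$-vector space of derivations of $\overline{K}$
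that come from regular sections of the pull-back of $T_X$ to some
normal finite cover. Put $\fv_j=\fv\cap F_j$ and $\fa=\sum_j\fv_j$.
\end{set}

Note that
\begin{equation}\label{eq:constants}
\textstyle\bigcap_j\Lambda_j=\C.
\end{equation}
Indeed, this field is $\Gal$-stable, so it is algebraic over its
intersection with $K$. A nonconstant function in that intersection
would have an ample polar divisor missing the image of a general fiber
of $U^0\to M$, which is absurd. It follows that there are at least two
sheets: otherwise $M$ is a point and $X\cong\P^n$.

By a {\it place} we mean a valuation $\nu$ of $\overline{K}$ extending
that of a prime divisor of $X$. Since $X$ is smooth and simply
connected, every finite quotient of $\Gal$ is generated by the inertia
groups of the places. We say that a sheet $j$ is {\it horizontal} at
$\nu$ if $\nu$ is trivial on $\Lambda_j$, that is, if the divisor of
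$U$ defined by $\nu\circ j$ dominates $M$. Prime divisors of $X$ are
ample, so every place has a horizontal sheet.

\begin{lemma}\label{lem:fields}
In the situation of \ref{setup2}:
\begin{itemize}
\item[\rm\ref{lem:fields}.1.] $v(\Lambda_j)\subset\Lambda_j$ for all
$v\in\fv$ and all $j$;
\item[\rm\ref{lem:fields}.2.] if $j$ is horizontal at $\nu$ and
$\gamma$ lies in the inertia group of $\nu$, then $\gamma$ fixes $j$
and every element of $\Lambda_j$, and $v-\gamma v\in\fv_j$ for all
$v\in\fv$;
\item[\rm\ref{lem:fields}.3.] $\fv=H^0(X,T_X)+\fa$;
\item[\rm\ref{lem:fields}.4.] each $\fv_j$ is finite dimensional and is
contained in $\sum_{i\neq j}\fv_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi$ be regular on an affine open set $M_1\subset M$. Take a
cover of $U$ on which $v$ is regular. As $p$ is \'etale on $U^0$, the
function $v(\varphi)$ is regular on the preimage of $M_1$. This
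preimage is proper over $M_1$, so $v(\varphi)$ is algebraic over
$\C(M)$. This proves \ref{lem:fields}.1.

If $j$ is horizontal, $p$ is unramified along the corresponding
divisor. So $\gamma$ fixes $j$ and preserves $\Lambda_j$. The field
$\Lambda_j$ injects into the residue field of $\nu$, hence $\gamma$
acts trivially on it. By \ref{lem:fields}.1, $v$ and $\gamma v$ then
agree on $\Lambda_j$, which gives \ref{lem:fields}.2. Consequently
$\Gal$ acts trivially on $\fv/\fa$, and averaging over the finite orbit
of $v$ yields \ref{lem:fields}.3.

Some element $\gamma$ of an inertia group moves a sheet. Number the
sheets so that $\gamma$ sends $1$ to $2$, and so that $3$ is horizontal
at that place. Let $w_1,\dots,w_r\in\fv_1$ be a maximal
$\overline{K}$-independent set, and write any $w\in\fv_1$ as
$\sum c_lw_l$. For $j\neq1$, the restrictions of the $w_l$ to
$\Lambda_j$ are independent, because $F_1\cap F_j=0$. By
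\ref{lem:fields}.1 and Cramer's rule, $c_l\in\Lambda_j$. From
$c_l\in\Lambda_3\cap\Lambda_2$ we get
$c_l=\gamma^{-1}c_l\in\Lambda_1$. So $c_l\in\C$ by
(\ref{eq:constants}), and $\dim\fv_1=r$.

The $\fv_j$ are conjugate, so they all have dimension $r$. The map
$1-\gamma:\fv_1\to\fv_3$ is injective since $F_1\cap F_2=0$, and hence
bijective. Thus $\fv_3\subset\fv_1+\fv_2$, and \ref{lem:fields}.4
follows by conjugation.
\end{proof}

Let $\Gamma$ be the quotient of $\Gal$ by the subgroup acting trivially
on $\fa$ and on the set of sheets. It is finite and nontrivial. Let
$q:W\to X$ be the corresponding normal Galois cover, and
$B\neq\emptyset$ its branch divisor.

\begin{lemma}\label{lem:group}
The identity component $G$ of $\Aut(W)$ is a linear algebraic group
with Lie algebra $\fv$, and it preserves $q^{-1}(B)$. Every connected
reductive subgroup $L\subset G$ normalized by $\Gamma$ commutes with
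$\Gamma$.
\end{lemma}

\begin{proof}
The cover $W$ is canonically attached to the minimal component, so the
identity component of $\Aut(X)$ preserves $B$. Hence vector fields on
$X$ lift to vector fields on $W$ tangent to $q^{-1}(B)$.

Let us check that the elements of $\fa$ are such vector fields too. We
may assume that $\fa\neq0$, so that $\Gamma$ acts faithfully on $\fa$.
Since $W$ is normal, it is enough to work at a general point of a
component $D$ of $q^{-1}(B)$. Fix a place over $D$. Its inertia group
moves some element of $\fa$, so by \ref{lem:fields}.2 only one sheet is
horizontal. By \ref{lem:fields}.4 we need only consider $w\in\fv_j$
with $j$ not horizontal. Then $w$ annihilates a function
$\varphi\in\C(W)$ of nonzero order along $D$. In local coordinates in
which $q=(u^l,x_2,\dots,x_n)$ we have
$$w=\alpha u^{1-l}\partial_u+\sum_{i\geq2}\beta_i\partial_{x_i},$$
with $\alpha$ and $\beta_i$ regular. The equation
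$w(\varphi)/\varphi=0$ shows that $\alpha u^{-l}$ is regular. Thus $w$
is regular and tangent to $D$.

Conversely, every vector field on $W$ belongs to $\fv$. So $G$ has Lie
algebra $\fv$ and preserves the ample divisor $q^*B$. In particular it
is linear.

Let $\gamma\in\Gamma$ fix a component $D$ of $q^{-1}(B)$ pointwise. It
acts on the general normal line to $D$ by a constant root of unity. For
$g\in L$, the commutator $[\gamma,g]$ therefore lies in the subgroup
$L'\subset L$ acting trivially on $D$ and on its general normal line.
Being normal in $L$, the group $L'$ is reductive. It acts unipotently
on the tangent space of $W$ at a general point of $D$, hence trivially.
Linearizing at that point we get $L'=1$. Since the elements $\gamma$
generate $\Gamma$, we are done.
\end{proof}

\begin{prop}\label{prop:linear}
In the situation of \ref{setup} and \ref{setup2}, assume that
$\delta(Z_0,Z_\infty)=e$. Then $X$ admits a $\C^*$-action whose general
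orbit map has degree $e$, and whose source and sink have codimensions
at least $e_0$ and $e_\infty$. Moreover $Z_0$ is not a point.
\end{prop}

\begin{proof}
Take $\pi:Y\to X$ as in Proposition \ref{prop:bound} and embed $\C(Y)$
in $\overline{K}$. The generator $\sigma$ of the action on $Y$ belongs
to $\fv$, so it is a vector field on $W$. If $w\in W$ and $y\in Y$ are
the images of a general point of a common cover, then
$$q(\exp(s\sigma)w)=f_y(\exp s)$$
for small $s$, and hence for all $s\in\C$. Thus
$\gamma_0=\exp(2\pi i\sigma)$ belongs to $\Gamma$, and $|\Gamma|\sigma$
generates a one-parameter subgroup $\lambda:\C^*\to G$. Its source and
sink are mapped by $q$ into $Z_0$ and $Z_\infty$.

By Mostow's theorem (cf. \cite{M}), the group $G\Gamma$ is the
semidirect product of its unipotent radical $R$ and a reductive
subgroup containing $\Gamma$, and every reductive subgroup is conjugate
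into the latter by an element of $R$. Let $L$ be its identity
component, and choose $u\in R$ with $u\lambda u^{-1}\subset L$. By
Lemma \ref{lem:group}, $\sigma'=\operatorname{Ad}(u)\sigma$ descends to
$X=W/\Gamma$. The commutator $[u,\gamma_0]$ lies in $R\cap L\Gamma=1$,
so $\exp(2\pi i\sigma')=\gamma_0$ acts trivially on $X$. Therefore
$\sigma'$ generates a $\C^*$-action on $X$. Its general orbit map has
degree $e$, because $u$ acts trivially on numerical classes. Its source
and sink have the same dimensions as those of $\lambda$. This proves
the first assertion.

Suppose that $Z_0$ is a point. The points at distance at least $e$ from
$Z_\infty$ form an open set, and their distance is exactly $e$ by
Proposition \ref{prop:bound}. So we may assume that $Z_0\notin B$.
Since $u$ preserves $q^{-1}(B)$, the source of the action on $X$ is
then a point outside $B$. As $B$ is closed and invariant, it misses the
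open cell $\C^n$ attracted to this point. So $q$ is \'etale over
$\C^n$, and $\Gamma$ is trivial, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality is Proposition \ref{prop:bound}, and equalized actions
attain it by Lemma \ref{lem:action}. Assume that equality holds and
that $\rho(X)=1$.

If $X\cong\P^n$ then $e_0+e_\infty=n+1$, and the action fixing two
complementary linear subspaces gives \ref{thm:main}.1. If $X$ is any
other manifold of linear type, \ref{thm:main}.1 follows from
Proposition \ref{prop:linear} and \ref{lem:action}.1.

Suppose that $X$ is not of linear type, and take $\pi:Y\to X$ as in
Proposition \ref{prop:bound}. By Theorem \ref{thm:rigid}, the generator
of the action on $Y$ comes from a vector field on $X$. So $\pi$ is
equivariant for a $\C^*$-action on $X$, whose general orbit maps are
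the $f_y$. Its source $X_0$ and its sink $X_\infty$ are contained in
$Z_0$ and $Z_\infty$. By \ref{lem:action}.1,
$$e_0+e_\infty=\deg f_y\geq\codim X_0+\codim X_\infty\geq
e_0+e_\infty.$$
Hence $X_0=Z_0$ and $X_\infty=Z_\infty$. Finally, the action is
equalized by \ref{lem:action}.2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hss}]
The statements are clear for $\P^n$, so assume $X\not\cong\P^n$. Let
$Z$ be a subvariety for which the open set
$$V=\{x:\ \delta(x,Z)\geq n+\codim Z\}$$
is nonempty. Equality holds on $V$ by Theorem \ref{thm:main}, so $X$ is
not of linear type by Proposition \ref{prop:linear}. By
\ref{thm:main}.2, every $x\in V$ is the source of an equalized action
with sink $Z$.

Consider the algebraic group of automorphisms of $X$ that fix $Z$
pointwise and act on $N_{Z/X}$ by a scalar. The kernel of this scalar
character contains no nontrivial torus, so the group has rank one. The
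actions above are maximal tori in it, hence they are conjugate. Thus
$V$ lies in one orbit of $\Aut(X)$. Any two such open sets meet, so
$X^\circ$ is an open orbit.

For $x\in X^\circ$, identify the cell attracted to $x$ with $\C^n$, on
which $\C^*$ acts by homotheties. The Lie algebra $\fg=H^0(X,T_X)$
consists of polynomial vector fields on $\C^n$. It is stable under
homotheties, so it contains their homogeneous parts. As $\fg$ surjects
onto $T_{X,x}$, it contains all constant vector fields. So the
translations of $\C^n$ extend to $X$, which proves \ref{thm:hss}.1.

The isotropy algebra of $x$ is the sum of the homogeneous parts of
degree at least one. If $\Aut(X)$ is reductive this is a parabolic
subalgebra, so the orbit $X^\circ$ is closed and $X^\circ=X$. If
$X^\circ=X$, then $X=G/P$ is rational homogeneous of Picard number one,
and a one-parameter subgroup of $P$ acts by homotheties on the tangent
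space. Then the unipotent radical of $P$ is abelian, that is, $X$ is an
irreducible Hermitian symmetric space.

Conversely, the automorphism group of such a space is reductive. The
center of a Levi factor of $P$ acts on $\fg$ with weights $0,\pm1$. It
defines an equalized action whose source is the base point. By Theorem
\ref{thm:main} and homogeneity, $X^\circ=X$.
\end{proof}

\begin{rem}
The condition $X^\circ\neq\emptyset$ alone does not imply homogeneity.
The weights $(0,0,1,1,1)$ on $\C^5$ define an equalized action on
$\G(1,4)$ whose source is a point. The smooth hyperplane section
$p_{02}+p_{13}=0$ is invariant and contains that point, but it is not
homogeneous.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:drum}]
We have $\iota\leq\delta(Z_0,Z_\infty)\leq e_0+e_\infty\leq\iota$, so
equality holds throughout. Assume that $X\not\cong\P^n$. The general
orbit closures of the action given by \ref{thm:main}.1 have degree
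$\iota$, so they belong to a minimal component. If $X$ were of linear
type we could use this component in \ref{setup2}. The generator of the
action would be a nonzero $\Gal$-invariant element of some $F_j$, hence
of all of them, which is impossible.

Thus \ref{thm:main}.2 applies. Every nontrivial orbit closure has
degree at least $\iota$. By the proof of Lemma \ref{lem:action}, it is
also part of a chain of orbits of degree $\iota$ from $Z_0$ to
$Z_\infty$. So it joins $Z_0$ to $Z_\infty$, there are no other fixed
points, and we get \ref{thm:drum}.2.

Suppose now that $n=2r\geq4$ and $(e_0,e_\infty)=(2,r)$. Then
$\iota=r+2\leq n$, so $X\not\cong\P^n$. The open sets
$X\setminus Z_\infty$ and $X\setminus Z_0$ are the total spaces of
$N_{Z_0/X}$ and $N_{Z_\infty/X}$. In particular $Z_0$ and $Z_\infty$
have Picard number one. The space $E$ of nontrivial orbits carries a
$\P^1$-bundle structure $p_0:E\to Z_0$ and a $\P^{r-1}$-bundle
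structure $p_\infty:E\to Z_\infty$. The orbits parametrized by a line
in a fiber of one projection define a morphism $\P^2\to X$, in which
they are the lines through the origin. Looking at the line at infinity,
we see that the other projection maps the given line with degree
$\iota$. So it maps it birationally onto a rational curve of minimal
degree.

The fibers of $p_0$ therefore give a morphism from $Z_0$ to the Chow
variety of $Z_\infty$. It is nonconstant, and hence finite. So
$Z_\infty$, which has dimension $r$, is covered by a family of
dimension $2r-2$ of rational curves of minimal degree. Their degree
with respect to $-K_{Z_\infty}$ is then at least $r+1$. By \cite{CMS},
$Z_\infty\cong\P^r$ and the curves are lines. We obtain a finite
surjective morphism $g:Z_0\to\G(1,r)$, and $E$ is the pull-back of the
universal line.

Let $\ell$ be a line in a fiber of $p_\infty$ and put
$c=p_0^*g^*\cO(1)\cdot\ell\geq1$. From
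$$-K_E\cdot\ell=r,\qquad
-K_{E/Z_0}=2p_\infty^*\cO(1)-p_0^*g^*\cO(1),$$
we get $-K_{Z_0}\cdot p_0(\ell)=r+c$. So $Z_0$ is a Fano manifold of
pseudoindex $r+c$. The lines in a hyperplane of $\P^r$ and the lines
through a point outside it form disjoint subvarieties of $\G(1,r)$, of
codimensions $2$ and $r-1$. Applying Theorem \ref{thm:main} to
components of their preimages in $Z_0$ we find $r+c\leq r+1$. Hence
$c=1$ and $K_{Z_0}\equiv g^*K_{\G(1,r)}$. So $g$ is \'etale, and
therefore an isomorphism.

It follows that $N_{Z_0/X}$ is a twist of the universal quotient bundle
of rank two. Its degree on lines is $(r+2)-(r+1)=1$, so the twist is
trivial. Then $X\setminus Z_\infty$ is isomorphic to the complement, in
$\G(1,r+1)$, of the set of lines through a point. The two Fano
manifolds are thus isomorphic in codimension one. They have the same
anticanonical ring, and so $X\cong\G(1,r+1)$.
\end{proof}

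\end{document}
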